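\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{step}{Step}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\CP}{\mathbf{CP}^2}
\newcommand{\CPb}{\overline{\mathbf{CP}}{}^2}
\newcommand{\Mod}{\operatorname{Mod}}

\title[Exotic 4-manifolds with finite fundamental group]{Exotic smooth structures on 4-manifolds with finite fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 57R55, Secondary 57K43, 57R67}
\keywords{4-manifold; exotic smooth structure; Stein decomposition; Lefschetz fibration; finite fundamental group}

\begin{document}

\begin{abstract}
Let $G$ be any finite group of even order. We show that every closed oriented smooth $4$-manifold with fundamental group $G$ has infinitely many irreducible smooth structures, provided that $2e-3|\sigma|$ exceeds a constant depending only on $G$. If the universal cover is not spin, then infinitely many smooth structures exist as soon as $b_2^+$ and $b_2^-$ are both large. The manifolds need not be almost complex for either orientation. For groups of odd order, the same conclusions hold when $b_2^+$ is odd and $\sigma\leq 0$.
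\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}
It is not known whether every closed smooth $4$-manifold has an exotic smooth structure, let alone infinitely many. Most constructions begin with a special manifold and identify the homeomorphism type of the result afterwards. Akbulut and Yasui~\cite{AY} went in the other direction. Starting from an \emph{arbitrary} $2$-handlebody with $b_2\geq 1$, they used corks to produce any finite number of exotic Stein manifolds with its topological invariants. Their method needs a boundary, and in general it changes the homeomorphism type. In this paper we start from an arbitrary closed $4$-manifold, and we keep its homeomorphism type.\smallskip

For simply connected manifolds with odd $b_2^+$, infinite exotic families fill a large region of the geography plane (see J.~Park~\cite{Pa}, and \cite{BH} for further references). Gompf~\cite{Go} realized every finitely presented group by a symplectic $4$-manifold, and Fine--Panov~\cite{FP} showed that every closed oriented $4$-manifold is dominated by a symplectic one. Neither result prescribes the homeomorphism type.

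General results for non-trivial finite groups have concerned cyclic groups. After the work of Levine--Lidman--Piccirillo~\cite{LLP} and Stipsicz--Szab\'o~\cite{SS} on $\Z/2$, Baykur--Stipsicz--Szab\'o~\cite{BSS} found infinitely many smooth structures on the smoothable non-spin manifolds with group $\Z/(4k+2)$, with at most seven exceptions for each $k$. Ladu--Tagliente~\cite{LT} treated non-spin manifolds with group $\Z/4k$ and $\min\{b_2^+,b_2^-\}\geq 15$. They also gave irreducible examples of signature zero and even $b_2^+$ with group $\Z/2\times G$. Arabadji--Morgan~\cite{ArM} studied the geography of irreducible manifolds with group $\Z/2$.

For a general finite group $G$, the homeomorphism type also involves the $w_2$-type, a class in $H_4(G;\Z)$, and secondary bordism invariants. Our construction realizes all of these at once. We write $e$ for the Euler characteristic and $\sigma$ for the signature.

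\begin{theorem}\label{th:main}
For each finite group $G$ there is an integer $N$ with the following property. Let $X$ be any closed connected oriented smooth $4$-manifold with $\pi_1(X)\cong G$. If the order of $G$ is odd, assume that $b_2^+(X)$ is odd and $\sigma(X)\leq 0$.\smallskip\\
$(1)$ If $2e(X)-3|\sigma(X)|\geq N$, then $X$ is homeomorphic to infinitely many mutually non-diffeomorphic irreducible smooth $4$-manifolds. Their universal covers are minimal symplectic, for an orientation with $\sigma\leq 0$.\smallskip\\
$(2)$ If the universal cover of $X$ is not spin and $\min\{b_2^+(X),b_2^-(X)\}\geq N$, then $X$ has infinitely many smooth structures.
\end{theorem}

Here \emph{irreducible} means that every smooth connected sum decomposition has a homotopy sphere as a summand. For groups of even order, the only hypothesis in $(1)$ is the Hitchin--Thorpe inequality with an additive margin. This includes the manifolds with $b_2^+$ and $b_2^-$ both even, which are not almost complex for either orientation.

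Apart from the value of $N$, the inequality and the parity assumption are both forced by the last sentence of $(1)$. Indeed, a minimal symplectic $4$-manifold with $b_2^+>1$ has $2e+3\sigma\geq 0$ by Taubes~\cite{Ta2}. Also $e+\sigma\equiv 0\pmod 4$ on a symplectic manifold, and this congruence descends along covers of odd degree.\smallskip

The construction does not use finiteness of the group, and it gives the following as well.

\begin{theorem}\label{th:stable}
Let $X$ be a closed connected oriented smooth $4$-manifold. Suppose that $\pi_1(X)$ has an element of order two which survives in some finite quotient. Then $X\#k(S^2\times S^2)$ has infinitely many smooth structures for every sufficiently large $k$, of either parity.
\end{theorem}

We do not make $N$ explicit, and for cyclic groups the results quoted above reach much smaller manifolds. We prove nothing for groups of odd order when $b_2^+$ is even, and nothing for non-orientable manifolds.\smallskip

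The proof runs as follows. The Stein decomposition of Akbulut--Matveyev~\cite{AM}, in the form given by Baykur~\cite{Ba} after Etnyre--Fuller~\cite{EF}, leads to an achiral Lefschetz fibration mapping onto $X$. We replace each negative critical point by positive ones and commutators, inside a part of the fiber that maps trivially to $X$. This preserves the bordism class over $X$, up to signature. Sums with $K3$ surfaces then restore the fundamental group, as in~\cite{Go}. Finally we attach a piece which changes the parity of $b_2^+$ and becomes symplectic only in a cover. The theorems of Kreck and Hambleton--Kreck identify the homeomorphism type, and knot surgery~\cite{FS} gives the infinite families.

Several of these ideas have precedents. Dehn twists are written as products of commutators in~\cite{EKKOS}, and spin versions appear in~\cite{BH}. Our transfer argument is a simple case of the vanishing of twists in the rational homology of finite index subgroups of mapping class groups~\cite{Pu}. Quotients by free anti-symplectic involutions go back to Wang~\cite{Wa} and are central in~\cite{LLP,SS}. Reversing the symplectic orientation of a Lagrangian torus is a device from~\cite{MT,Sm}. It plays the role here that the choice of zig-zags plays in~\cite{AY}.\smallskip

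Sections~\ref{sec:stable} and~\ref{sec:sums} recall stable classification and symplectic sums. Section~\ref{sec:modification} studies Lefschetz fibrations. Section~\ref{sec:construction} gives the basic construction and detects the smooth structures. Section~\ref{sec:strengthening} adjusts the characteristic numbers and the parity, and Section~\ref{sec:proofs} proves the theorems above.

\section{Stable equivalence of 4-manifolds}\label{sec:stable}
Unless stated otherwise, manifolds are smooth, compact and oriented. Two closed connected $4$-manifolds are \emph{stably diffeomorphic} (resp.\ \emph{stably homeomorphic}) if they become orientation-preservingly diffeomorphic (resp.\ homeomorphic) after connected sums with copies of $S^2\times S^2$. The numbers of copies may differ. For $j\in\Z$, we write $jK3$ for the connected sum of $|j|$ copies of the $K3$ surface, with the orientation reversed if $j<0$.

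\begin{theorem}[Freedman~\cite{Fr}, Boyer~\cite{Bo}]\label{th:freedman}
Two simply connected spin $4$-manifolds with the same homology sphere as boundary and with isomorphic intersection forms are homeomorphic relative to the boundary.
\end{theorem}

In particular, a closed simply connected spin $4$-manifold of signature $-16j$ is stably homeomorphic to $jK3$.

\begin{theorem}[Hambleton--Kreck {\cite[Theorem~B]{HK}}]\label{th:cancel}
Let $X$ and $Z$ be stably homeomorphic closed connected $4$-manifolds with finite fundamental group and $e(X)=e(Z)$. If $Z$ has a topological connected summand $S^2\times S^2$, then $X$ and $Z$ are homeomorphic.
\end{theorem}

\begin{definition}
Fix a closed connected $4$-manifold $X$. An \emph{$X$-structure} on a manifold $M$ is a map $f\colon M\to X$ together with a spin structure on $TM\oplus f^*TX$. A homotopy of $f$ carries the spin structure along. If $f$ is constant, then an $X$-structure is just a spin structure on $M$. We give $X$ its tautological $X$-structure.

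For closed $4$-manifolds with $X$-structures, we write $M\sim M'$ if the difference of their bordism classes is represented by a spin manifold with a constant map.
\end{definition}

Kreck's theorem~\cite[Theorem~C]{Kr} says that closed $4$-manifolds with bordant normal $1$-smoothings are stably diffeomorphic. We need two consequences.

\begin{lemma}\label{lem:kreck}
Let $Z$ be a closed connected $4$-manifold with an $X$-structure. If $Z\sim X$ and $f_*\colon\pi_1(Z)\to\pi_1(X)$ is an isomorphism, then $Z$ is stably diffeomorphic to $X\#jK3$ for some $j\in\Z$.
\end{lemma}
\begin{proof}
Since $K3$ generates $\Omega_4^{\mathrm{spin}}$, the manifold $Z$ is bordant to some $X\#jK3$. Both maps to $X$ have degree one and are isomorphisms on $\pi_1$. By Poincar\'e duality over the group ring, they are onto on $\pi_2$. An $X$-structure is a lift of the stable normal bundle along a fibration $X\times B\mathrm{Spin}\to B\mathrm{SO}$, and we have just seen that our two lifts are $2$-connected. The Moore--Postnikov factorization of this fibration turns them into bordant normal $1$-smoothings.
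\end{proof}

\begin{lemma}\label{lem:finite}
For a finite group $G$, there are finitely many closed $4$-manifolds $X_1,\dots,X_r$ with $\sigma(X_i)\geq 0$ such that every closed connected $4$-manifold with fundamental group $G$ is stably homeomorphic to some $X_i\#jK3$ $(j\in\Z)$.
\end{lemma}
\begin{proof}
The normal $1$-types with group $G$ are determined by an element of the finite set $H^2(G;\Z/2)\cup\{\infty\}$. Each has a finitely generated fourth bordism group, which is rationally detected by the signature (see~\cite{Te}). Hence the quotient of this group by the class of $K3$ is finite. Choose one manifold for each coset that occurs, and add copies of $-K3$ to make its signature non-negative.
\end{proof}

Let $T\subset M$ and $T'\subset M'$ be tori of square zero. A \emph{fiber sum} along them is obtained by removing tubular neighborhoods and gluing the boundaries by an orientation-reversing disk bundle isomorphism $\nu T\to\nu T'$. Both $e$ and $\sigma$ are additive. If $M'-T'$ is simply connected, then the fundamental group of the sum is the quotient of $\pi_1(M)$ by the normal closure of the image of $\pi_1(T)$.

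\begin{lemma}\label{lem:Xsum}
Suppose that $M$ and $M'$ have $X$-structures, and that $\varphi\colon T\to T'$ is a diffeomorphism with $f'\circ\varphi$ homotopic to $f|_T$. Then some fiber sum covering $\varphi$ has an $X$-structure which extends the given ones and is bordant to $M\sqcup M'$. In particular, the fiber sum of spin manifolds can be made spin.
\end{lemma}
\begin{proof}
Choose a bundle isomorphism covering $\varphi$, and homotope $f$ and $f'$ to agree on $\nu T=\nu T'$. The spin structures differ by a class in $H^1(T;\Z/2)$. Changing the isomorphism by a map $T\to \mathrm{SO}(2)$ changes this class by the reduction of the corresponding integral class, so we can make it vanish. Attaching $\nu T\times I$ to $(M\sqcup M')\times I$ gives the bordism.
\end{proof}

\section{Symplectic sums and nuclei}\label{sec:sums}
A symplectic $4$-manifold is \emph{minimal} if it has no symplectic sphere of square $-1$. This property is invariant under deformation of the form.

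\begin{lemma}[Gompf~\cite{Go}, Usher~\cite{Us}]\label{lem:sum}
Let $(A,\omega)$ be a closed connected symplectic $4$-manifold. Let $L_1,\dots,L_r$ be disjoint Lagrangian tori, each non-zero in $H_2(A;\R)$.\smallskip\\
$(1)$ There is a closed $2$-form $\eta$ such that, for small $t\neq 0$, the form $\omega+t\eta$ is symplectic and makes every $L_i$ symplectic.\smallskip\\
$(2)$ For some of the indices $i$, form any fiber sum along $L_i$ with a closed symplectic manifold $(A_i,\omega_i)$ along a symplectic torus of square zero. The result has a symplectic form which, away from the gluing regions, is $\omega+t\eta$ on $A$ and a non-zero constant multiple of $\omega_i$ on $A_i$.\smallskip\\
$(3)$ If $A$ and all $A_i$ are minimal, and none is an $S^2$-bundle, then the result is minimal.
\end{lemma}
\begin{proof}
Choose a closed form with non-zero integral over every $L_i$. Add exact forms supported near the tori, so that it restricts to an area form on each. This gives $(1)$. Multiply $\omega_i$ by a positive or negative constant, so that the identification of the tori preserves orientation and area. Then $(2)$ is the symplectic sum theorem~\cite[Theorem~1.4]{Go}, and $(3)$ is~\cite[Theorem~1.1]{Us}.
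\end{proof}

A \emph{nucleus} $\mathcal N$ is a regular neighborhood of a cusp fiber and a section in an elliptic $K3$ surface. It is simply connected and spin, and its boundary is a homology sphere. The regular fiber $T$ and the section form a basis of $H_2(\mathcal N)$, and $\mathcal N-T$ is simply connected. If $T$ is Lagrangian, then the form $\eta$ that makes it symplectic can be supported in $\mathcal N$: start with a Thom form of the section.

\begin{definition}
A \emph{block} is a closed simply connected spin symplectic $4$-manifold $W$ containing the following disjoint submanifolds:
\begin{itemize}
\item[(i)] a symplectic torus $T_W$ of square zero with simply connected complement;
\item[(ii)] a nucleus whose fiber is Lagrangian.
\end{itemize}
Fiber sums with a block are always taken along $T_W$.
\end{definition}

Blocks are minimal, because they are spin. The $K3$ surface is a block. Indeed, write it as the symplectic sum of two rational elliptic surfaces, with a product form on the neck $T^2\times S^1\times I$. The three coordinate tori of the neck, placed at different levels, are the fibers of three disjoint nuclei (Gompf--Mrowka~\cite{GM}). One of these tori is symplectic, and the other two are Lagrangian.

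\section{Lefschetz fibrations and their modifications}\label{sec:modification}
A Lefschetz fibration has only positive critical points, unless it is called achiral. See~\cite{GS} for the basic facts.

\begin{theorem}[Baykur {\cite[Theorem~5.1]{Ba}}]\label{th:baykur}
Every closed connected $4$-manifold is a union $X=X_+\cup X_-$, where $X_+$ and $-X_-$ are Stein manifolds with Lefschetz fibrations over the disk. The vanishing cycles are homologically non-trivial, and the two fibrations induce the same open book on the common boundary.
\end{theorem}

Let $P$ be the page and $\Lambda=\partial P$ the binding. Gluing the two fibrations along their mapping tori, we obtain an achiral Lefschetz fibration
\begin{equation}\label{eq:achiral}
X-(\Lambda\times\operatorname{int}D^3)\longrightarrow S^2
\end{equation}
with fiber $P$. On the boundary $\Lambda\times S^2$ it is the projection. The group $\pi_1(X)$ is the quotient of $\pi_1(P)$ by the vanishing cycles.

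The next lemma is our tool for removing negative critical points.

\begin{lemma}\label{lem:local}
Let $S$ be a connected surface of genus at least $3$, and let $c\subset S$ be parallel to a component of $\partial S$. Let $R\to D$ be an achiral Lefschetz fibration over a disk with fiber $S$ and horizontal boundary $\partial S\times D$. Suppose that it has a single critical point, which is negative and has vanishing cycle $c$, and that $R$ is given a spin structure.

Then there is a Lefschetz fibration $R'\to\Sigma$ with fiber $S$, over a surface with one boundary component, with the following properties.\smallskip\\
$(1)$ Its horizontal boundary is $\partial S\times\Sigma$, it agrees with $R$ over $\partial\Sigma=\partial D$, and all its vanishing cycles are isotopic to $c$.\smallskip\\
$(2)$ For any spin structure on $\Sigma$, there is a spin structure on $R'$ which agrees with that of $R$ over $\partial\Sigma$. On $\partial S\times\Sigma$, it is the product of the given one with the one that $R$ induces on $\partial S$.
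\end{lemma}
\begin{proof}
The spin structures of $R$ and $D$ determine a spin structure on the vertical tangent bundle, away from the critical point. Let $q$ be its restriction to a fiber $S$. Over $\partial S\times D$ it is pulled back from $\partial S$.

Let $\Mod(S)$ be the mapping class group relative to the boundary. Let $\Gamma$ be the subgroup of classes that lift to automorphisms of $q$ equal to the identity over $\partial S$. Such a lift is unique, since $S$ is connected. The subgroup $\Gamma$ is a stabilizer in the finite set of spin structures relative to $\partial S$, so it has finite index $n$. It contains the monodromy $t_c^{-1}$ of $R$.

The group $\Mod(S)$ is perfect, because the genus is at least $3$ (see~\cite{Ko}). Hence the transfer homomorphism $\Mod(S)\to\Gamma/[\Gamma,\Gamma]$ is trivial. The twist $t_c$ is central in $\Mod(S)$ and lies in $\Gamma$, so its transfer is the class of $t_c^{\,n}$. Thus $t_c^{\,n}\in[\Gamma,\Gamma]$, and we can write
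\[
t_c^{-1}=t_c^{\,n-1}\prod_{i=1}^{h}[\varphi_i,\psi_i]\qquad(\varphi_i,\psi_i\in\Gamma).
\]
This factorization defines $R'$ over a surface $\Sigma$ of genus $h$. Over $n-1$ disks it is a copy of $R$ with the orientation of the base reversed, and over their complement it is a bundle with monodromy in $\Gamma$. This gives $(1)$.

The lifts of the monodromies give a spin structure on the vertical tangent bundle of the bundle part, pulled back from $\partial S$ along the horizontal boundary. By uniqueness of the lifts, it agrees over each boundary circle with the one coming from $R$. Now add the spin structure of $\Sigma$. On each of the $n-1$ circles, and on $\partial\Sigma$, it restricts to the structure that bounds a disk. Hence the sum extends over the copies of $R$ and satisfies $(2)$.
\end{proof}

\begin{definition}
A Lefschetz fibration $p\colon Y\to B$ with closed connected fiber $F$ and closed connected base $B$ is \emph{prepared} if it has the following data.
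\begin{itemize}
\item[(i)] A product subfibration $H_0\times B$, where $H_0\subset F$ has genus two and one boundary component. All vanishing cycles are non-separating curves in the complement of $H_0$.
\item[(ii)] A once-punctured torus $B_0\subset B$, and a trivialization $p^{-1}(B_0)=F\times B_0$ compatible with (i).
\end{itemize}
\end{definition}

Let $a_1,b_1,a_2,b_2$ and $x_1,y_1,\dots,x_h,y_h$ be standard systems of simple closed curves on $H_0$ and $B$. Let $x_1',y_1'$ be parallel copies of $x_1,y_1$. Given any non-separating simple closed curves $\gamma_1,\dots,\gamma_s\subset F-H_0$, choose disjoint parallel non-separating curves $\alpha_1,\dots,\alpha_s\subset B_0$. The $s+2h+2$ tori
\begin{equation}\label{eq:tori}
\gamma_i\times\alpha_i,\qquad a_1\times x_j,\qquad a_2\times y_j,\qquad b_1\times x_1',\qquad b_2\times y_1'
\end{equation}
are mutually disjoint.

\begin{lemma}\label{lem:prepared}
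Let $Y$ be a prepared fibration.\smallskip\\
$(1)$ $Y$ has a symplectic form for which the tori \eqref{eq:tori} are Lagrangian.\smallskip\\
$(2)$ Every connected finite cover $\widetilde Y$ is minimal. Each component of the preimage of a torus in \eqref{eq:tori} is non-zero in $H_2(\widetilde Y;\R)$.\smallskip\\
$(3)$ The group $\pi_1(F)$ maps onto the quotient of $\pi_1(Y)$ by the fundamental groups of these tori. The kernel contains $\pi_1(H_0)$ and all the $\gamma_i$.
\end{lemma}
\begin{proof}
$(1)$ Let $F'=F-\operatorname{int}H_0$, and let $Y'\to B$ be the subfibration with fiber $F'$. Fix an area form $\omega_F$ on $F$ and a primitive $\lambda$ on $F'$. Cover $B$ by $\operatorname{int}B_0$ and by small disks that miss the curves $\alpha_i$, with each critical value in only one disk.

Over each member $U$ of the cover, choose a $1$-form $\lambda_U$ on $Y'$ which equals $\lambda$ near the horizontal boundary, such that $d\lambda_U$ is positive on the fibers. If $U$ has no critical value, we pull back $\lambda$ by a trivialization, using the given one over $B_0$. Otherwise, we add to $\lambda$ a closed form supported in $\operatorname{int}F'$, so that its integral over the non-separating vanishing cycle is zero. We then use the standard exact model~\cite[Section~1.2]{Se}, in which $d\lambda_U$ is K\"ahler near the critical point.

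Patch these forms by a partition of unity on $B$. The differential of the result extends by $\omega_F$ over $H_0\times B$. We get a closed form $\theta$ which is positive on the fibers and K\"ahler near the critical points. By the Thurston--Gompf argument (see~\cite[Theorem~10.2.18]{GS}), $\theta+Cp^*\omega_B$ is symplectic for an area form $\omega_B$ and large $C$. It is a product form near each torus in \eqref{eq:tori}.\smallskip

$(2)$ The cover $\widetilde Y$ is a Lefschetz fibration over a finite cover of $B$, which has positive genus. No fiber contains a sphere. Such a fibration is minimal by Stipsicz~\cite{St}. Each torus in \eqref{eq:tori} meets a product of dual curves transversely in one point. A component of its preimage thus meets the preimage of the dual torus in a non-empty set of points of the same sign.\smallskip

$(3)$ The group $\pi_1(Y)$ is generated by the fiber and a section $\{\mathrm{pt}\}\times B\subset H_0\times B$. The tori kill the section, $H_0$ and the $\gamma_i$.
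\end{proof}

\section{Exotic 4-manifolds with symplectic covers}\label{sec:construction}

\subsection{Construction}
\begin{definition}
Let $Z$ be a closed connected $4$-manifold, and let $\widetilde Z$ be the cover defined by an epimorphism $\rho$ from $\pi_1(Z)$ to a finite group. We call $Z$ \emph{good} (for $\rho$) if $b_2^+(\widetilde Z)>1$ and the following holds: $Z$ contains a nucleus, and $\widetilde Z$ has a minimal symplectic form for which all lifts of the fiber of this nucleus are Lagrangian.
\end{definition}

We do not ask the form to be invariant under the deck group, even up to sign. This freedom is essential in Subsection~\ref{subsec:parity}.

Fix a closed connected $4$-manifold $X$ and an epimorphism $\rho\colon\pi_1(X)\to G$ to a finite group. For a manifold $M$ with a map to $X$, we write $\widetilde M$ for the induced $G$-cover. We start from the fibration \eqref{eq:achiral}, and we regard $P\subset X$ as the fiber over a base point $z_0$.

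\begin{step}\label{step1}
\emph{Close up the fiber.} Obtain a surface $Q$ from $-P$ by replacing finitely many disjoint interior disks with surfaces having one boundary component, which we call \emph{handles}. We require a handle $H$ of genus three and a handle $H_0$ of genus two, and we allow further handles. Put $F=P\cup_\Lambda Q$. Let $r\colon F\to P\subset X$ be the map which collapses each handle to a point and then folds $-P$ onto $P$. Define
\[
Y_0=\bigl(X-(\Lambda\times\operatorname{int}D^3)\bigr)\cup (Q\times S^2).
\]
This is an achiral Lefschetz fibration $p\colon Y_0\to S^2$ with fiber $F$. Its vanishing cycles are non-separating, since they are homologically non-trivial in the retract $P$.

Attaching $Q\times D^3$ to $X\times I$ along $\Lambda\times D^3$ gives a bordism from $X$ to $Y_0$. We extend the $X$-structure over it. Homotope the identity of $X$, relative to $P$, so that on $\Lambda\times D^3$ it is the projection to $\Lambda\times\{z_0\}$. There the $X$-structure is the product of an $X$-structure on $\Lambda$ with $D^3$. The fiber $P$, normally framed by the base, inherits an $X$-structure which bounds this one. Reverse it, and extend it over the handles by constant maps and any spin structures. The product of the resulting structure on $Q$ with $D^3$ is the desired extension.

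Thus $Y_0$ is bordant to $X$. The map $f\colon Y_0\to X$ equals $r$ on the fiber over $z_0$, and it is constant on each of $H\times S^2$ and $H_0\times S^2$.
\end{step}

\begin{step}\label{step2}
\emph{Remove the negative critical points.} Let $D$ be a small disk around a negative critical value, and let $c$ be the vanishing cycle. Join $c$ to $H$ by an arc that avoids $H_0$. Let $S$ be a regular neighborhood of the union of $c$, $H$ and this arc, and let $S^c$ be the closure of its complement in the fiber. Then $S$ has genus three, and $c$ is parallel to one of its two boundary components. We have
\[
p^{-1}(D)=R\cup(S^c\times D),
\]
where $R$ is a fibration as in Lemma~\ref{lem:local}, and the product structure extends that of $H_0\times D$.

The inclusion $H\subset R$ is a homotopy equivalence, so $f|_R$ is null-homotopic. Make $f$ constant on $R$. Then contract $D$ to make $f$ factor through $S^c$ on $S^c\times D$. These homotopies can be supported near $p^{-1}(D)$ and fixed on $H_0\times S^2$. Now $R$ is spin, and the $X$-structure on $S^c\times D$ is a product.

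Take $R'\to\Sigma$ from Lemma~\ref{lem:local}. Choose a $3$-dimensional handlebody $J$ with $\partial J=\Sigma\cup D$, and a spin structure on $J$. Replace $p^{-1}(D)$ by
\[
R'\cup(S^c\times\Sigma).
\]
By Lemma~\ref{lem:local}(2), the $X$-structure extends, with a constant map on $R'$ and as a product on $S^c\times\Sigma$.

This operation preserves the $\sim$-class. Indeed, attach $S^c\times J$ along $S^c\times D$ to the product bordism. The new boundary is the modified manifold, except that it contains $R\cup(\partial S\times J)$ in place of $R'$. These two pieces are spin, have constant maps, and have the same spin boundary. Hence the two bordism classes differ by a closed spin manifold with a constant map.

Apply this operation to every negative critical point.
\end{step}

\begin{step}\label{step3}
\emph{Add a product region.} Apply the same operation, with $S$ empty, to a disk around $z_0$. That is, replace $F\times D$ by $F\times B_0$ for a once-punctured torus $B_0$. We obtain a prepared fibration $Y\to B$ with $Y\sim X$. The map $f$ is constant on $H_0\times B$, and on $F\times B_0$ it is the projection to $F$ followed by $r$.
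\end{step}

\begin{step}\label{step4}
\emph{Restore the fundamental group.} The kernel of $r_*\colon\pi_1(F)\to\pi_1(X)$ is normally generated by $\pi_1(H_0)$ and the following non-separating curves in $F-H_0$:
\begin{itemize}
\item standard curves on the handles other than $H_0$;
\item the doubles of a system of arcs cutting $P$ into a disk, chosen to avoid the disks that were replaced by handles;
\item the vanishing cycles of \eqref{eq:achiral} in $P$.
\end{itemize}
Use these curves as $\gamma_1,\dots,\gamma_s$ in \eqref{eq:tori}. The map $f$ is null-homotopic on each of the tori. Using Lemma~\ref{lem:Xsum}, sum $Y$ with a $K3$ surface, carrying a constant map, along each of them. Call the result $Z_0$.
\end{step}

\begin{proposition}\label{prop:Z0}
We have $Z_0\sim X$, and $f_*\colon\pi_1(Z_0)\to\pi_1(X)$ is an isomorphism. The manifold $Z_0$ is good for $\rho$, and $e(Z_0)+\sigma(Z_0)\equiv 0\pmod 4$.
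\end{proposition}
\begin{proof}
The first claim follows from the construction. By Lemma~\ref{lem:prepared}(3), the inclusion of $F$ induces a surjection $\pi_1(X)=\pi_1(F)/\ker r_*\to\pi_1(Z_0)$. Its composition with $f_*$ is the identity, so $f_*$ is an isomorphism.

The cover $\widetilde Z_0$ is the sum of $\widetilde Y$ with $K3$ surfaces along all lifts of the tori. By Lemmas~\ref{lem:prepared} and~\ref{lem:sum}, it is minimal symplectic, and the nuclei in the $K3$ summands still have Lagrangian fibers. There are at least two disjoint nuclei, so $b_2^+>1$. Finally, $e+\sigma$ is divisible by $4$ for the symplectic manifolds $Y$ and $K3$.
\end{proof}

\subsection{Detecting smooth structures}
\begin{proposition}\label{prop:detect}
Let $Z$ be good. There are manifolds $Z^{(g)}$ $(g\geq 1)$ with the following properties.\smallskip\\
$(1)$ Each $Z^{(g)}$ is homeomorphic to $Z$, and the cover $\widetilde Z^{(g)}$ is minimal symplectic.\smallskip\\
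$(2)$ For each $m\geq 0$, the manifolds $Z^{(g)}\#m\CPb$ represent infinitely many diffeomorphism types, even if orientations are ignored.
\end{proposition}
\begin{proof}
Let $\mathcal N\subset Z$ be the nucleus and $T$ its fiber. Choose a fibered knot of genus $g$, and let $A_g$ be the product of $S^1$ with its $0$-surgery. This manifold is aspherical, spin and symplectic. It contains a symplectic torus $T_g$ of square zero, the product of $S^1$ with the core of the surgery. It also contains a symplectic surface $F_g$ of genus $g$ and square zero that meets $T_g$ once, namely the capped Seifert surface.

Let $\mathcal N_g$ be a spin fiber sum of $\mathcal N$ and $A_g$ along $T$ and $T_g$. Put $Z^{(g)}=(Z-\operatorname{int}\mathcal N)\cup\mathcal N_g$. This is knot surgery~\cite{FS}. The manifold $\mathcal N_g$ is simply connected, since $\mathcal N-T$ is simply connected and $\pi_1(A_g-\nu T_g)$ is normally generated by the boundary. The torus $T$, and the surface $C$ sewn from the section and $F_g$, form a basis of $H_2(\mathcal N_g)$. The intersection form is even, of rank two and signature zero. By Theorem~\ref{th:freedman}, $Z^{(g)}$ is homeomorphic to $Z$.

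Let $\omega$ be the given form on $\widetilde Z$. In each lift $\mathcal N^i$ of $\mathcal N$, choose a closed form $\eta_i$, supported there, which is an area form on the fiber. Apply Lemma~\ref{lem:sum} to the two forms
\[
\omega+t(\eta_1+\eta_2+\cdots)\qquad\text{and}\qquad\omega+t(-\eta_1+\eta_2+\cdots).
\]
We get two minimal symplectic forms on $\widetilde Z^{(g)}$, which agree outside the first lift of $\mathcal N_g$. This proves $(1)$.

Let $K$ and $K'$ be their canonical classes. We evaluate them on the first lift of $\mathcal N_g$. Both vanish on $T$, by the adjunction formula. In a symplectic sum along tori, suppose that a surface is sewn from two surfaces, each meeting its torus once positively. Then the canonical class takes on it the sum of the two original values plus $2$ (see~\cite[Lemma~2.4]{IP}). Orient $T$ by $t\eta_1$, orient the section to meet $T$ positively, and let $a$ be the value of the canonical class of $\omega$ on the section. Then
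\[
\langle K,C\rangle=a+(2g-2)+2=a+2g.
\]
For the second form the orientation of $T$ is reversed, so the same formula applies to $-C$. It gives $\langle K',-C\rangle=-a+2g$. Therefore $\langle K-K',C\rangle=4g$. Since $\partial\mathcal N$ is a homology sphere and the forms agree elsewhere, $K-K'$ is $4g$ times a primitive class, modulo torsion.

By Taubes~\cite{Ta1}, both $K$ and $K'$ are Seiberg--Witten basic classes. After blowing up, the canonical classes of the two blown-up forms are again basic, and they have the same difference. Now suppose that infinitely many $Z^{(g)}\#m\CPb$ were diffeomorphic to one manifold. That manifold has only finitely many covers of the given degree. For each cover and each orientation with $b_2^+>1$, there are only finitely many basic classes. This would bound $g$, which proves $(2)$.
\end{proof}

\section{Strengthening the construction}\label{sec:strengthening}

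\subsection{Changing the Euler characteristic and the signature}
\begin{lemma}\label{lem:addblock}
Let $Z$ be good and let $W$ be a block. Then there is a good manifold $Z'$ homeomorphic to $Z\#W\#(S^2\times S^2)$. In particular $e(Z')=e(Z)+e(W)$, and $e+\sigma$ is unchanged modulo $4$.
\end{lemma}
\begin{proof}
Replace the nucleus $\mathcal N\subset Z$ by its spin fiber sum $\mathcal N'$ with $W$. Then $\mathcal N'$ is simply connected. It has an even indefinite form with the same rank and signature as that of $\mathcal N\#W\#(S^2\times S^2)$. Theorem~\ref{th:freedman} gives the homeomorphism. The cover $\widetilde Z'$ is the sum of $\widetilde Z$ with copies of $W$ along the lifts of the fiber. By Lemma~\ref{lem:sum}, the nucleus of $W$ makes $Z'$ good.
\end{proof}

Manifolds like the following are known from symplectic geography (cf.\ \cite{Pa,BH}). We include a construction, because we need the tori in the definition of a block.

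\begin{lemma}\label{lem:blocks}
There is a block of signature $16$. There is also an integer $N_0>0$ such that every multiple of $4$ that is at least $N_0$ is a sum of Euler characteristics of blocks of signature zero.
\end{lemma}
\begin{proof}
For a surface $S_0$ of large genus $g_0$ with one boundary component, the signature is non-zero on $H_2(\Mod(S_0))$ (Harer~\cite{Ha}; see also~\cite{EKKOS}). So there is an $S_0$-bundle over a closed surface $B_1$, trivial along the boundary, with signature $\sigma_0>0$. After passing to a finite cover of the base, its monodromy preserves a spin structure on $S_0$. Let $h_0$ be the genus of $B_1$.

For $n\geq 1$ and $\delta,\delta'\in\{0,1\}$, put $g=ng_0+2+\delta$ and $h=nh_0+1+\delta'$. Take a closed fiber of genus $g$ containing $H_0$ and $n$ copies of $S_0$, all disjoint. Take as base the connected sum of $n$ copies of $B_1$ and $1+\delta'$ tori. Let each copy of $B_1$ act simultaneously on all copies of $S_0$, and let the tori act trivially. This defines a prepared fibration $Y$ without critical points. By Novikov additivity, $\sigma(Y)=n^2\sigma_0$. As in the proof of Lemma~\ref{lem:local}, the monodromy lifts uniquely to a spin structure on the fiber, relative to $H_0$. So $Y$ is spin, and $16$ divides $n^2\sigma_0$.

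In \eqref{eq:tori}, let the $\gamma_i$ be the $2g-4$ standard curves outside $H_0$, with repetitions allowed. Any number $k\geq 2g+2h-2$ of tori can be obtained in this way. Take spin fiber sums with $K3$ surfaces along all of them. By Lemmas~\ref{lem:prepared} and~\ref{lem:sum}, the result $W$ is simply connected, spin and symplectic. It contains two disjoint nuclei with Lagrangian fibers. Perturbing the form inside one of them makes $W$ a block. We have
\[
\sigma(W)=n^2\sigma_0-16k,\qquad e(W)/4=(g-1)(h-1)+6k.
\]
Fix $n$ so large that $n^2\sigma_0/16-1\geq 2g+2h-2$ for all four choices of $(\delta,\delta')$. Taking $k=n^2\sigma_0/16-1$ gives signature $16$. Taking $k=n^2\sigma_0/16$ gives four blocks of signature zero. The alternating sum of their four values of $e/4$ is $1$, so these positive integers have greatest common divisor $1$. The second claim follows.
\end{proof}

\subsection{Changing the parity}\label{subsec:parity}
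So far $e+\sigma$ has been divisible by $4$. We now change this. Keep $X$ and $\rho$ as in Section~\ref{sec:construction}, and assume that $u\in\pi_1(X)$ has order two and $\rho(u)\neq 1$.

\begin{lemma}\label{lem:piece}
There are a closed $4$-manifold $M$ with an $X$-structure and a torus $T_M\subset M$ of square zero with the following properties.\smallskip\\
$(1)$ $M\sim\emptyset$ and $e(M)+\sigma(M)\equiv 2\pmod 4$.\smallskip\\
$(2)$ The map $f|_{T_M}$ is a circle bundle projection $T_M\to S^1$ followed by a loop representing $u$.\smallskip\\
$(3)$ $\pi_1(M-T_M)=\pi_1(M)$, and $f_*$ maps this group isomorphically onto $\langle u\rangle$.\smallskip\\
$(4)$ The double cover of $M$ is minimal symplectic and simply connected, and the preimage of $T_M$ is a symplectic torus.
\end{lemma}
\begin{proof}
Let $\Sigma\subset\R^3$ be the genus two boundary of a thickened horizontal disk with two holes. We take it symmetric under $\tau=-\mathrm{id}$ and under the reflection in the horizontal plane. Then $\tau$ acts freely on $\Sigma$. Let $\gamma$ be the outer equator, and let $c$ and $c'=\tau(c)$ be the equators of the holes. Let $d$ be a curve, preserved by the reflection, that meets each of $c$ and $\gamma$ once and misses $c'$ and $d'=\tau(d)$. All five curves are non-separating, and $c,d,c',d'$ normally generate $\pi_1(\Sigma)$.

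The quotient $B'=\Sigma/\tau$ is non-orientable with Euler characteristic $-1$. So $x=w_1(B')$ satisfies $w_2(B')=x^2\neq 0$. Choose a map $\phi\colon B'\to X$ which induces $x\colon\pi_1(B')\to\Z/2=\langle u\rangle$. Define a linear involution $\tau'$ of $\R^3$ as follows:
\[
\tau'=\begin{cases}\text{the reflection in the horizontal plane}&\text{if }\phi^*w_2(X)=0,\\ \tau&\text{if }\phi^*w_2(X)=x^2.\end{cases}
\]
Attach a small tube to the upper face of $\Sigma$, away from the five curves, and attach its image under $\tau'$. The resulting surface $\Sigma'$ has genus four and bounds a $\tau'$-invariant handlebody $J$. Let $a,b$ be standard curves on the upper tube. Put
\[
M_0=(\Sigma'\times\Sigma)/(\tau'\times\tau),\qquad T_M=(\gamma\times\gamma)/(\tau'\times\tau).
\]
The involution is free and preserves the orientation. We have $e(M_0)=6$ and $\sigma(M_0)=0$. On each copy of $\gamma$ the involution is the identity or a half rotation, so $T_M$ is a torus of square zero. Let $f$ be the projection $M_0\to B'$ followed by $\phi$. Then $(2)$ holds.

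The manifold $M_0$ bounds $V=(J\times\Sigma)/(\tau'\times\tau)$. This is a codimension zero submanifold of the total space of a rank three vector bundle $E\to B'$. In the two cases, $w(E)$ is $1+x$ and $(1+x)^3$ respectively. As $w(TB')=1+x+x^2$, the class $w_2(TB'\oplus E)$ is $0$ and $x^2$ respectively. So it equals $\phi^*w_2(X)$. Hence $V$ has an $X$-structure, and we give $M_0$ the null-bordant structure on its boundary.

Consider the following six tori in $\Sigma'\times\Sigma$:
\begin{itemize}
\item the products of $c,c',d,d'\subset\Sigma'$ with four disjoint parallel copies of $c\subset\Sigma$;
\item the products of $a,b\subset\Sigma'$ with two disjoint parallel copies of $d\subset\Sigma$.
\end{itemize}
These tori, their images under $\tau'\times\tau$, and $\gamma\times\gamma$ are mutually disjoint. Indeed, two tori of the same kind have disjoint second factors, and two of different kinds have disjoint first factors. The torus $\gamma\times\gamma$ misses the first kind in the second factor, and the second kind in the first factor. All thirteen are Lagrangian for a product form and are homologically essential. The twelve other than $\gamma\times\gamma$ normally generate $\pi_1(\Sigma'\times\Sigma)$.

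The six tori embed in $M_0$, and $f$ is null-homotopic on each of them. Let $M$ be the sum of $M_0$ with $K3$ surfaces along them, as in Lemma~\ref{lem:Xsum}. Then $(1)$ holds, and $f_*$ maps $\pi_1(M)=\Z/2$ onto $\langle u\rangle$. Lemma~\ref{lem:sum}, applied to all thirteen tori, gives $(4)$.

It remains to check that the meridian of $T_M$ is trivial in $M-T_M$. The torus $d\times d$ meets $\gamma\times\gamma$ once. Hence, in $(\Sigma'\times\Sigma)-(\gamma\times\gamma)$, the meridian is a commutator of two loops, one of which is $d\times\{y\}$ with $y\notin\gamma$. Since $\Sigma-\gamma$ is connected, this loop is freely homotopic, in the complement of $\gamma\times\gamma$, to a loop on one of the six tori. The sums with $K3$ kill that loop, and so they kill the meridian.
\end{proof}

\begin{proposition}\label{prop:Z1}
There is a manifold $Z_1\sim X$ such that $f_*\colon\pi_1(Z_1)\to\pi_1(X)$ is an isomorphism, $Z_1$ is good for $\rho$, and $e(Z_1)+\sigma(Z_1)\equiv 2\pmod 4$.
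\end{proposition}
\begin{proof}
Represent $u$ by a generic loop in $-P$ with at least one double point. In Step~\ref{step1}, place a genus one handle at each double point, and use it as a bridge. We obtain a non-separating simple closed curve $\gamma_0\subset Q-H_0$ such that $r(\gamma_0)$ represents $u$. Add a torus $T_0=\gamma_0\times\alpha_0$ to the list \eqref{eq:tori}, but do not sum it with $K3$ in Step~\ref{step4}.

By Lemma~\ref{lem:piece}(2), there is a diffeomorphism $T_0\to T_M$ that commutes with the maps to $X$ up to homotopy. Let $Z_1$ be the fiber sum of $Z_0$ and $M$ given by Lemma~\ref{lem:Xsum}. Then $Z_1\sim X$, and $e+\sigma\equiv 2\pmod 4$.

By Lemma~\ref{lem:piece}(2) and (3), the group $\pi_1(M-\nu T_M)$ is generated by the boundary, and the meridian is trivial in it. Hence $\pi_1(Z_0-\nu T_0)\to\pi_1(Z_1)$ is onto and factors through $\pi_1(Z_0)$. Its composition with $f_*$ is the isomorphism of Proposition~\ref{prop:Z0}. So $f_*$ is an isomorphism on $\pi_1(Z_1)$.

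Since $\rho(u)\neq 1$, the cover $\widetilde M$ is a disjoint union of copies of the double cover of $M$. Each copy contains exactly one torus over $T_M$. Thus $\widetilde Z_1$ is obtained from $\widetilde Y$ by fiber sums along disjoint essential Lagrangian tori. Each summand is a $K3$ surface or a copy of this double cover, and is attached along a single symplectic torus. Lemma~\ref{lem:sum} shows that $Z_1$ is good, with a nucleus from one of the $K3$ surfaces of Step~\ref{step4}.
\end{proof}

Combining the results so far, we get the following.

\begin{proposition}\label{prop:summary}
Let $X$ be a closed connected $4$-manifold, and let $\rho\colon\pi_1(X)\to G$ be an epimorphism to a finite group. Let $\varepsilon\in\{0,2\}$. If $\varepsilon=2$, assume that $\rho$ is non-trivial on some element of order two. Then $X$ is stably homeomorphic to a manifold $Z$ which is good for $\rho$ and satisfies $e(Z)+\sigma(Z)\equiv\varepsilon\pmod 4$.
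\end{proposition}
\begin{proof}
Take $Z_0$ or $Z_1$. By Lemma~\ref{lem:kreck}, it is stably diffeomorphic to some $X\#jK3$. Apply Lemma~\ref{lem:addblock} $|j|$ times, with the block of signature $16$ if $j>0$ and with $K3$ if $j<0$. The result is stably homeomorphic to the connected sum of $X$ with a simply connected spin manifold of signature zero, and hence to $X$.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}
In the next lemma, ``good'' refers to the universal cover.

\begin{lemma}\label{lem:geography}
For a finite group $G$, there is an integer $N_1$ with the following property. Let $X'$ be a closed connected $4$-manifold with $\pi_1(X')\cong G$ and $\sigma(X')\leq 0$. Let $e_0$ be an integer with $2e_0+3\sigma(X')\geq N_1$. Assume that $e_0+\sigma(X')$ is even, and that it is divisible by $4$ if $|G|$ is odd. Then $X'$ is stably homeomorphic to a good manifold $Z$ with $e(Z)=e_0$ which has a topological summand $S^2\times S^2$.
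\end{lemma}
\begin{proof}
Take $X_1,\dots,X_r$ from Lemma~\ref{lem:finite}. Proposition~\ref{prop:summary} gives good manifolds $Z_{i,\varepsilon}$, stably homeomorphic to $X_i$, with $e+\sigma\equiv\varepsilon\pmod 4$. Here $\varepsilon=0$ if $|G|$ is odd. If $|G|$ is even, then $G$ has an element of order two, and both values of $\varepsilon$ occur. Let $N_1$ be $2N_0$ plus the maximum of $2e+3\sigma$ over these finitely many manifolds.

The manifold $X'$ is stably homeomorphic to some $X_i\#jK3$. We have $j\geq 0$, since $\sigma(X')\leq 0\leq\sigma(X_i)$. Choose $\varepsilon\equiv e_0+\sigma(X')\pmod 4$, and apply Lemma~\ref{lem:addblock} to $Z_{i,\varepsilon}$ with $j$ copies of $K3$. The result is good and stably homeomorphic to $X'$. Its Euler characteristic falls short of $e_0$ by
\[
e_0-e(Z_{i,\varepsilon})-24j=\tfrac12\Bigl(\bigl(2e_0+3\sigma(X')\bigr)-\bigl(2e(Z_{i,\varepsilon})+3\sigma(Z_{i,\varepsilon})\bigr)\Bigr).
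\]
This is a multiple of $4$, and it is at least $N_0$. By Lemmas~\ref{lem:blocks} and~\ref{lem:addblock}, we can make it up with blocks of signature zero. They also provide the summand $S^2\times S^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Put $N=\max\{N_1,1\}$. If $|G|$ is even, orient $X$ so that $\sigma(X)\leq 0$. Note that $e(X)+\sigma(X)=2+2b_2^+(X)$.\smallskip

$(1)$ Apply Lemma~\ref{lem:geography} with $X'=X$ and $e_0=e(X)$. By Theorem~\ref{th:cancel}, the resulting good manifold $Z$ is homeomorphic to $X$. Proposition~\ref{prop:detect} gives infinitely many smooth structures $Z^{(g)}$ with minimal symplectic universal covers.

These covers are irreducible, since minimal symplectic $4$-manifolds with residually finite fundamental group are irreducible~\cite{HaK}. This settles the case $G=1$. Otherwise, suppose that $Z^{(g)}=A\#A'$. Since $G$ is finite, we may assume that $A'$ is simply connected. The universal cover is then the connected sum of the universal cover of $A$ with $|G|\geq 2$ copies of $A'$. Hence $A'$ is a homotopy sphere.\smallskip

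$(2)$ Put $m=-\sigma(X)$. Apply Lemma~\ref{lem:geography} to the signature zero manifold $X'=X\#m\CP$, with $e_0=2+2b_2^+(X)$. For the resulting good manifold $Z$, the blow-up $Z\#m\CPb$ has the same Euler characteristic as $X$. It is stably homeomorphic to $X\#m(\CP\#\CPb)$.

Since the universal cover of $X$ is not spin, $w_2(X)$ is non-zero on some spherical class. So the two surgeries on a null-homotopic circle in $X$ give the same manifold, that is, $X\#\CP\#\CPb\cong X\#(S^2\times S^2)$ (cf.\ \cite[Section~5.2]{GS}). Thus $Z\#m\CPb$ is stably homeomorphic to $X$, and by Theorem~\ref{th:cancel} it is homeomorphic to $X$. Proposition~\ref{prop:detect}(2) now gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:stable}]
Choose $\rho$ to be non-trivial on an element of order two. For each $\varepsilon\in\{0,2\}$, let $Z$ be given by Proposition~\ref{prop:summary}. Then $Z\#a(S^2\times S^2)$ is homeomorphic to $X\#b(S^2\times S^2)$ for some $a$ and $b$. By Lemmas~\ref{lem:addblock} and~\ref{lem:blocks}, $Z\#2l(S^2\times S^2)$ is homeomorphic to a good manifold for every large $l$. Hence so is $X\#k(S^2\times S^2)$, for every large $k$ with
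\[
e(X)+\sigma(X)+2k\equiv\varepsilon\pmod 4.
\]
The two values of $\varepsilon$ give both parities of $k$. Proposition~\ref{prop:detect} completes the proof.
\end{proof}

\begin{remark}
$(1)$ The case $\varepsilon=0$ of the last proof uses no assumption on $\pi_1(X)$, and $\rho$ may be taken trivial there.\smallskip\\
$(2)$ When the universal cover is spin, the $11/8$ conjecture allows manifolds with $\frac{11}{8}|\sigma|\leq e<\frac32|\sigma|$. With the orientation for which $\sigma<0$, their universal covers cannot be symplectic, so our method does not reach them.
\end{remark}

\end{document}
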